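\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,a4wide}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}
\newcommand{\ii}{{\rm i}}\newcommand{\p}{\partial}
\newcommand{\cH}{\mathcal H}\newcommand{\cC}{\mathcal C}\newcommand{\cQ}{\mathcal Q}
\newcommand{\cI}{\mathcal I}\newcommand{\cJ}{\mathcal J}\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}\newcommand{\cT}{\mathcal T}\newcommand{\cY}{\mathcal Y}
\newcommand{\cL}{\mathcal L}\newcommand{\cE}{\mathcal E}\newcommand{\cZ}{\mathcal Z}
\newcommand{\bT}{\mathbf T}\newcommand{\bM}{\mathbf M}\newcommand{\bX}{\mathbf X}
\newcommand{\fm}{\mathfrak m}\newcommand{\se}{\mathsf e}
\newcommand{\tV}{\widetilde V}\newcommand{\tY}{\widetilde Y}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}
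\theoremstyle{definition}\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title[Stability of Dirac standing waves]{On stability of standing waves of nonlinear Dirac equations under arbitrary perturbations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study standing waves of the Soler model in $\R^3$ which are linearly stable and whose internal modes, if any, are radial and satisfy the Fermi golden rule. We prove that they are orbitally and asymptotically stable under all small perturbations in $H^s$, $s>3/2$, with no symmetry assumption. The solution splits into a free wave and a Lorentz boosted bi-frequency solitary wave. We then verify all the hypotheses for an open set of nonlinearities, for which stability is therefore unconditional.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns solutions of nonlinear Dirac equations (NLDE) which start near a standing wave. The energy is strongly indefinite, so the Lyapunov functionals used for the nonlinear Schr\"odinger equation (NLS) are not available, and orbital and asymptotic stability have to be proved together. Boussa\"id and Cuccagna \cite{BC} did this for perturbations that share two discrete symmetries with the wave, under spectral hypotheses for which they had no example. Here we allow arbitrary small perturbations, provided the internal modes are radial, and we give examples.

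\subsection{The nonlinear Dirac equation}
For $m>0$ and $u:\R\times\R^3\to\C^4$ consider
\begin{equation}\label{NLDE}
\ii u_t-D_mu+g(u^\dagger\beta u)\beta u=0,\qquad u(0)=u_0,
\end{equation}
where $D_m=-\ii\alpha\cdot\nabla+m\beta$, $\alpha_j=\left(\begin{smallmatrix}0&\sigma_j\\ \sigma_j&0\end{smallmatrix}\right)$, $\beta=\left(\begin{smallmatrix}I&0\\0&-I\end{smallmatrix}\right)$, and $\sigma_j$ are the standard Pauli matrices. Charge conjugation is $\cC u=\ii\beta\alpha_2u^*$. Given functions $a,b$ of $|x|$ and $\xi\in\C^2$, put
\[
\psi_\xi=\big(a\,\xi,\ \ii b\,\sigma\cdot\hat x\,\xi\big),\qquad \hat x=x/|x|,\qquad \psi=\psi_{\se_1},
\]
where $\se_1,\se_2$ is the standard basis of $\C^2$. Let $\cQ$ be the real space of these $\psi\in L^2$ with $a,b$ real, and let $\cQ_\C=\cQ+\ii\cQ$. A standing wave is a solution $e^{-\ii\omega t}\phi_\omega$ with $0\ne\phi_\omega\in\cQ$.

Standing waves belong to a larger family. For $|v|<1$ set
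\[
\gamma=(1-|v|^2)^{-1/2},\qquad B_vx=x+\tfrac{\gamma^2}{\gamma+1}(v\cdot x)v,\qquad S_v=\sqrt{\tfrac{\gamma+1}2}\big(1+\tfrac{\gamma}{\gamma+1}\alpha\cdot v\big).
\]
For $\zeta=(\xi,\eta)$ in $\mathbb H=\{(\xi,\eta)\in\C^2\times\C^2:|\xi|^2-|\eta|^2=1\}$ set
\[
\Psi_{\omega,v,\zeta}(x)=S_v\big(e^{\ii\omega\gamma v\cdot x}\phi_{\omega,\xi}(B_vx)+e^{-\ii\omega\gamma v\cdot x}\,\cC\phi_{\omega,\eta}(B_vx)\big).
\]
Then
\begin{equation}\label{waves}
\Psi_{\omega,v,e^{-\ii\omega t/\gamma}\zeta}(x-y-vt)
\end{equation}
solves \eqref{NLDE}. These are the boosts of the bi-frequency waves of Boussa\"id and Comech \cite{BCo1}. They depend on $14$ real parameters.

\subsection{State of the art}
Equation \eqref{NLDE} is the Soler model \cite{Soler}. For the existence of standing waves see \cite{ES,Ounaies}. The closest earlier result is the main theorem of \cite{BC}. It gives asymptotic stability for $\omega\in(m/3,m)$ and for data in $H^k$, $k\ge4$, such that
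\begin{equation}\label{sym}
u_0(-x)=\beta u_0(x),\qquad u_0(-x_1,-x_2,x_3)={\rm diag}(\sigma_3,\sigma_3)u_0(x).
\end{equation}
It assumes linear stability, absence of resonances, nonresonance conditions and a Fermi golden rule (FGR). Condition \eqref{sym} removes translations, boosts, rotations and the eigenvalues $\pm2\omega$ of the linearization, which are embedded when $3\omega>m$. The removal of \eqref{sym} and the construction of examples are both left open there, see \cite[Remarks 1.9 and 1.6]{BC}.

The eigenvalues $\pm2\omega$ are related to an $SU(1,1)$ symmetry \cite{Galindo} and to the waves \eqref{waves}. As observed in \cite{BCK}, these waves prevent general perturbations from relaxing to a standing wave. Spectral stability for $\omega$ near $m$ is proved in \cite{BCo2} for $g(\varrho)\sim|\varrho|^\kappa$. In $\R^3$ this needs $\kappa\le2/3$, so $g$ is not smooth, and nonlinear stability is not addressed. Other nonlinear results treat one dimension \cite{CPS,CPSh} or small waves trapped by a potential \cite{CT}. For moving solitons of other equations see \cite{Cuccagna,CLY}. We know of no earlier nonlinear stability theorem for \eqref{NLDE} that is free of symmetry assumptions, nor of one that is unconditional.

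\subsection{Hypotheses}
\begin{itemize}
\item[(H:1)] $g\in C^\infty(\R,\R)$ and $g(0)=0$.
\item[(H:2)] There are an open interval $\mathcal O\subset(0,m)$ and standing waves $\phi_\omega$, $\omega\in\mathcal O$, which depend smoothly on $\omega$ in the Schwartz space $\mathcal S$. For some $\delta>0$ all $x$-derivatives of $\phi_\omega$ are $O(e^{-\delta|x|})$.
\item[(H:3)] For a fixed $\omega_0\in\mathcal O$, the wave $\phi=\phi_{\omega_0}$ is linearly stable, with $n\ge0$ radial internal modes $0<\lambda_1<\dots<\lambda_n<m-\omega_0$, in the sense of Definition \ref{def:stab}.
\item[(H:4)] We have $\lambda\cdot\mu\ne m-\omega_0$ for $\mu\in\mathbb N_0^n$. If $N$ is the integer part of $(m-\omega_0)/\lambda_1$, then $\lambda\cdot\mu\notin2\omega_0\Z$ for $\mu\in\Z^n$ with $0<|\mu|\le2N+3$.
\item[(H:5)] The Fermi golden rule \eqref{FGR} holds.
\end{itemize}
The last two hypotheses are void if $n=0$.

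\subsection{Main results}

\begin{theorem}\label{th:main}
Assume {\rm(H:1)--(H:5)} and let $s>3/2$. There are $\epsilon_0,C>0$ such that, if $\epsilon:=\|u_0-\phi\|_{H^s}<\epsilon_0$, the solution of \eqref{NLDE} exists for all $t\ge0$ and
\[
\sup_{t\ge0}\ \inf_{\theta\in\R,\,y\in\R^3}\|u(t)-e^{-\ii\theta}\phi(\cdot-y)\|_{H^s}\le C\epsilon .
\]
Moreover there are $\omega_+\in\mathcal O$, $v_+\in\R^3$, $\zeta_+\in\mathbb H$, $h_+\in H^s$ with
\[
|\omega_+-\omega_0|+|v_+|+|\zeta_+-(\se_1,0)|+\|h_+\|_{H^s}\le C\epsilon,
\]
and $C^1$ functions $\vartheta,y$ with $\dot\vartheta\to\omega_+\sqrt{1-|v_+|^2}$ and $\dot y\to v_+$, such that
\begin{equation}\label{asym}
\lim_{t\to+\infty}\big\|u(t)-\Psi_{\omega_+,v_+,e^{-\ii\vartheta(t)}\zeta_+}(\cdot-y(t))-e^{-\ii tD_m}h_+\big\|_{H^s}=0 .
\end{equation}
\end{theorem}

\begin{theorem}\label{th:ex}
There are a nondecreasing $h_0\in C^\infty(\R)$, zero near $(-\infty,0]$ and constant near $+\infty$, a compact interval $I$ and numbers $\varpi_0,\delta_0>0$ with the following property. Let $h\in C^\infty(\R,\R)$ with $h(0)=0$ and $\|h-h_0\|_{C^4(I)}<\delta_0$, and let $c>1/\delta_0$. Then $g=2mc^{-2}h$ satisfies {\rm(H:2)} on
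\[
\mathcal O=\{m-2mc^{-2}\varpi:\ |\varpi-\varpi_0|<\delta_0\},
\]
and {\rm(H:3)} holds with $n=0$ at every $\omega_0\in\mathcal O$. Hence the conclusions of Theorem \ref{th:main} hold for these waves with no further assumption.
\end{theorem}

\begin{remark}
The set of nonlinearities in Theorem \ref{th:ex} is open and, by the Weierstrass theorem, contains polynomials. The family of limits in \eqref{asym} cannot be reduced, because \eqref{waves} are exact solutions. The inequality $3\omega_0>m$ is not assumed. When it holds, the FGR coefficients are automatically nonnegative (Lemma \ref{lem:sign}), as in \cite{BC}.
\end{remark}

\begin{remark}
Theorem \ref{th:main} does not cover nonradial internal modes, which \cite{BC} allows inside the class \eqref{sym}. Its spectral hypothesis concerns all of $L^2$, and it includes the absence of resonances. We do not verify (H:5) in an example with $n\ge1$, and we say nothing on whether the cubic model $g(\varrho)=\varrho$ satisfies (H:3).
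\end{remark}

Outside the class \eqref{sym}, a nonradial mode may fail to radiate at all. In the next statement $\cL_\pm$ are the operators \eqref{Lpm}.

\begin{proposition}\label{prop:counter}
Assume {\rm(H:1)--(H:2)}. Suppose that, on $\cQ$, $\cL_+$ is invertible and $\cL_-$ has an eigenvalue in $(0,m-\omega_0)$. Then the linearization has a nonradial internal mode of positive signature, and \eqref{asym} fails for data arbitrarily close to $\phi$.
\end{proposition}

The general scheme (modulation, smoothing estimates, FGR) is that of \cite{BC}. We also take from there the addition of a damping term on the discrete modes, which \cite{BC} credits to Nakanishi--Schlag and Beceanu. In place of the infinite dimensional Darboux and Birkhoff theorems we use the refined profiles of Cuccagna and Maeda \cite{CM}. Three further points are needed.

First, we modulate along all the waves \eqref{waves}, so that the modes $\pm2\omega$ become parameters and need not decay. The map which produces these waves acts on time dependent radial solutions too, and so it carries the radial internal modes with it.

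Second, the motion of the wave adds a term $\dot y\cdot\nabla$ to the linearization. For the Schr\"odinger and Klein--Gordon equations such terms are treated in \cite{Beceanu,CJ}. The Dirac flow gains no derivative, and we argue instead by averaging over long time windows (Proposition \ref{prop:lin}).

Third, for a step nonlinearity the linearized NLS is a rank one perturbation in each angular sector and can be analyzed by hand. Smoothed piecewise linear nonlinearities were used in a similar spirit for kinks, see \cite{Kopylova}. The passage from NLS to NLDE uses the observation of \cite{BCo2} that the spectrum near $\pm2m$ is governed by a scalar Schr\"odinger operator.

\subsection{Notation and preliminaries}
The product $\langle f,f'\rangle=\int f^\dagger f'\,dx$ is antilinear in $f$. We set $\|f\|_{H^{k,l}}=\|\langle x\rangle^l\langle\nabla\rangle^kf\|_{L^2}$, $L^{2,l}=H^{0,l}$ and $\cY^\pm=H^{s,\pm2}$. We use freely that $H^s$ is an algebra, the Moser estimates, and the resulting local well-posedness of \eqref{NLDE} in $H^s$. Repeated indices $k,l$ are summed.

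\subsection{Structure of the article}
Sections \ref{s:setup} and \ref{s:spec} describe the symmetries and define linear stability. Section \ref{s:disp} and the Appendix contain the linear estimates. In Section \ref{s:nf} we choose coordinates. Theorem \ref{th:main} is proved in Sections \ref{s:dyn} and \ref{s:fgr}, and the other two results in Section \ref{s:ex}.

\section{Set up and symmetries}\label{s:setup}

\subsection{Set up}
Write \eqref{NLDE} as $u_t=X(u)$ and put $\Omega(f,f')=\Im\langle f,f'\rangle$. Let $Q(u)=\|u\|_{L^2}^2$ and $E(u)=\langle u,D_mu\rangle-\int G(u^\dagger\beta u)\,dx$, where $G'=g$ and $G(0)=0$. Then
\begin{equation}\label{ham}
dE(u)f=-2\Omega(f,X(u)),\quad dQ(u)f=-2\Omega(f,-\ii u),\quad \Omega(X'(u)f,f')=-\Omega(f,X'(u)f').
\end{equation}
The antiunitary involution $\cC$ commutes with $\alpha_j$ and anticommutes with $\beta$ and $D_m$. Boldface denotes doubling: $\mathbf r=(r,\cC r)$, and $\Phi_\omega=(\phi_\omega,\cC\phi_\omega)$. On $\C^8$-valued functions put $\Sigma_3={\rm diag}(1,-1)$ and $[U,U']=\langle U,\Sigma_3U'\rangle$, so that $[\mathbf t,\mathbf r]=2\ii\Omega(t,r)$.

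For $u=e^{-\ii\omega t}(\phi_\omega+r)$ the linearized equation is $\ii\mathbf r_t=\cH_\omega\mathbf r$, with
\[
\cH_\omega=D_m-\omega\Sigma_3+V_\omega,\qquad V_\omega=-g\beta-g'\,\beta\Phi_\omega(\Sigma_3\beta\Phi_\omega)^\dagger .
\]
Here $g,g'$ are evaluated at $\phi_\omega^\dagger\beta\phi_\omega$. Both $\cH_\omega$ and $V_\omega$ are symmetric for $[\cdot,\cdot]$. The antilinear map $\cJ(U_1,U_2)=(\cC U_2,\cC U_1)$ fixes doubled vectors, anticommutes with $\cH_\omega$, and satisfies $[\cJ U,\cJ U']=-\overline{[U,U']}$. At $\omega_0$ we write $\cH=\cH_0+V$ with $\cH_0=D_m-\omega_0\Sigma_3$.

\subsection{Symmetries}
For $\psi\in\cQ_\C$ and $\zeta\in\mathbb H$ put $\cE_\zeta\psi=\psi_\xi+\cC\psi_\eta$. For $\psi(t)$ with values in $\cQ_\C$ put
\[
(\mathcal B_{v,\zeta}\psi)(t,x)=S_v(\cE_\zeta\psi)\big(\gamma(t-v\cdot x),B_v(x-vt)\big).
\]

\begin{lemma}\label{lem:sym}
We have $(\p_t-X)(\mathcal B_{v,\zeta}\psi)=S_v^{-2}\mathcal B_{v,\zeta}\big((\p_t-X)(\psi)\big)$.
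\end{lemma}

\begin{proof}
We have $\cC\psi_\eta=(-\ii b^*\sigma\cdot\hat x\,\eta',a^*\eta')$ with $\eta'=-\ii\sigma_2\eta^*$. Hence $\psi_\xi^\dagger\beta\,\cC\psi_\eta=0$ pointwise, and
\[
(\cE_\zeta\psi)^\dagger\beta\,\cE_\zeta\psi=(|\xi|^2-|\eta|^2)(|a|^2-|b|^2)=\psi^\dagger\beta\psi .
\]
The operators $D_m$ and $\beta$ act on $(a,b)$ in a way that does not depend on $\xi$, and $\cC$ commutes with $\ii D_m$ and $\ii\beta$. So $X(\cE_\zeta\psi)=\cE_\zeta X(\psi)$. The rest is Lorentz covariance: $S_v\beta S_v=\beta$, and $S_v(\p_t+\alpha\cdot\nabla)S_v$ is the operator $\p_t+\alpha\cdot\nabla$ of the boosted variables.
\end{proof}

Since $\gamma(t-v\cdot x)=t/\gamma-\gamma v\cdot(x-vt)$, the lemma applied to $e^{-\ii\omega t}\phi_\omega$ gives the solutions \eqref{waves}. Near the orbit of $\phi$ we parametrize them by $p=(\theta,y,q)$, $q=(\omega,v,\xi_2,\eta)$:
\begin{equation}\label{param}
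\Psi_p=e^{-\ii\theta}\Psi_{\omega,v,(\xi,\eta)}(\cdot-y),\qquad \xi=\big(\sqrt{1+|\eta|^2-|\xi_2|^2},\ \xi_2\big).
\end{equation}
The wave $\phi$ corresponds to $q_0=(\omega_0,0,0,0)$ and $p_0=(0,0,q_0)$. In these coordinates $X(\Psi_p)=Y^k\p_k\Psi_p$, where $Y$ is the vector field
\begin{equation}\label{Y}
\dot\theta=\omega/\gamma,\qquad\dot y=v,\qquad\dot\eta=-2\ii\omega\eta/\gamma,\qquad(\dot\omega,\dot v,\dot\xi_2)=0 .
\end{equation}

\section{Spectrum and linear stability}\label{s:spec}

Let $t_k=\p_k\Psi_{p_0}$, $1\le k\le14$. They span over $\R$ the same space as
\begin{equation}\label{tangent}
\ii\phi,\quad\p_j\phi,\quad\phi_{\se_2},\quad\ii\phi_{\se_2},\quad\p_\omega\phi,\quad(\tfrac12\alpha_j+\ii\omega_0x_j)\phi,\quad\cC\phi_\eta\ \ (\eta\in\C^2).
\end{equation}
Differentiating $X(\Psi_p)=Y^k\p_k\Psi_p$ gives $-\ii\cH\mathbf t_k=\p_kY^l(p_0)\mathbf t_l$. So the span of the $\mathbf t_k$ is invariant, and on it $\cH$ has the eigenvalues $0$ and $\pm2\omega_0$.

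The real space $\bX=\{(\psi,\cC\psi'):\psi,\psi'\in\cQ\}$ is invariant under $\cH_\omega$ and $\cJ$. We call the elements of $\bX+\ii\bX$ \emph{radial}. On $\cQ$ put
\begin{equation}\label{Lpm}
\cL_-=D_m-\omega-g\beta,\qquad\cL_+=\cL_--2g'\beta\phi_\omega\phi_\omega^\dagger\beta .
\end{equation}
Then $\cH_\omega(\psi,\cC\psi)=(\cL_+\psi,-\cC\cL_+\psi)$. By \eqref{d1} below,
\begin{equation}\label{R0}
R_0(\tau)=(\cH_0-\tau)^{-1}=\ii\int_0^\infty e^{\ii\tau t}e^{-\ii t\cH_0}\,dt
\end{equation}
extends to a bounded continuous function of $\tau$, $\Im\tau\ge0$, with values in $B(H^{k,2},H^{k,-2})$.

\begin{definition}[Linear stability]\label{def:stab}
The wave $\phi$ is linearly stable with radial internal modes $\lambda_1,\dots,\lambda_n$ if the following hold.
\begin{itemize}
\item[(1)] There are $\Xi_j\in\bX$ with $\cH\Xi_j=\lambda_j\Xi_j$ and $[\Xi_j,\Xi_j]=1$.
\item[(2)] Let $\bT$ be the complex span of the $\mathbf t_k$, $\Xi_j$ and $\cJ\Xi_j$. If $\Im\tau\ge0$ and $U\in L^{2,-2}$ satisfies $U=-R_0(\tau)VU$ and $[\bT,U]=0$, then $U=0$.
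\end{itemize}
\end{definition}

Condition (2) follows from hypotheses of the usual kind: $\cH$ has no resonances, thresholds included; its only eigenvalues are $0,\pm2\omega_0,\pm\lambda_j$; the generalized kernel has dimension $10$; and the other eigenspaces have dimensions $2$ and $1$ respectively. Indeed $U$ then lies in $\bT$, while $[\cdot,\cdot]$ is nondegenerate on the generalized kernel and definite on each of the other eigenspaces.

\begin{lemma}\label{lem:T}
Assume {\rm(H:1)--(H:4)}.
\begin{itemize}
\item[(1)] The vectors $\mathbf t_k,\Xi_j,\cJ\Xi_j$ are a basis of $\bT\subset\mathcal S$, and $[\cdot,\cdot]$ is nondegenerate on $\bT$.
\item[(2)] On radial vectors, the spectrum of $\cH$ in $(\omega_0-m,m-\omega_0)$ consists of $0$ and the simple eigenvalues $\pm\lambda_j$. The operator $\cL_+$ is invertible on $\cQ$.
\end{itemize}
\end{lemma}

\begin{proof}
Eigenfunctions in the gap are Schwartz functions. The linear relations among the $\mathbf t_k$ form a space invariant under $DY(p_0)$. If it is not trivial, it contains an eigenvector of $DY(p_0)$. This gives a real relation among the $\cC\phi_\eta$, or among $\ii\phi,\phi_{\se_2},\ii\phi_{\se_2},\p_j\phi$. There is none, since the parity $u\mapsto\beta u(-x)$ separates $\p_j\phi$ from the other three. The $\Xi_j,\cJ\Xi_j$ belong to further, distinct eigenvalues.

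The radical of $[\cdot,\cdot]$ in $\bT$ is $\cH$-invariant. If it is not trivial, it contains an eigenvector $U\in\mathcal S$ with a real eigenvalue $\tau$. Then $U=-R_0(\tau)VU$, against Definition \ref{def:stab}. This proves (1).

The $[\cdot,\cdot]$-orthogonal complement of $\bT$ is invariant and contains no eigenvector with eigenvalue in the gap. Apart from $\ii\phi$ and $\p_\omega\phi$, the vectors \eqref{tangent} are orthogonal to $\cQ_\C$, by parity or because $\se_1\perp\se_2$. So the radial generalized eigenvectors in the gap are spanned by $\Sigma_3\Phi,\p_\omega\Phi,\Xi_j,\cJ\Xi_j$, and the radial kernel is $\C\Sigma_3\Phi$. This kernel contains no $(\psi,\cC\psi)\neq0$ with $\psi\in\cQ$. The Fredholm alternative gives (2).
\end{proof}

Let $P_d$ be the $[\cdot,\cdot]$-orthogonal projection onto $\bT$, and set
\[
P_c=1-P_d,\qquad\tV=V-\ii P_d .
\]
The operator $P_d$ has a Schwartz kernel and commutes with $\cH$.

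\section{Smoothing and dispersive estimates}\label{s:disp}

\begin{lemma}\label{lem:free}
There is $\varsigma>0$ such that, for $k\in\R$ and $|y|\le|t|/2$,
\begin{gather}
\|(e^{-\ii tD_m}f)(\cdot+y)\|_{H^{k,-2}}\lesssim\langle t\rangle^{-3/2}\|f\|_{H^{k,2}},\label{d1}\\
\|e^{-\ii tD_m}f\|_{L^\infty}\lesssim\langle t\rangle^{-1-\varsigma}\|f\|_{\cY^+},\qquad\|e^{-\ii tD_m}f\|_{L^2_tL^\infty_x}\lesssim\|f\|_{H^s}.\label{d2}
\end{gather}
\end{lemma}

\begin{proof}
Write $e^{-\ii tD_m}=\sum_\pm e^{\mp\ii t\Lambda}\Pi_\pm$, where $\Lambda=\sqrt{m^2-\Delta}$ and the projections $\Pi_\pm$ are multipliers of order $0$. Let $K_j(t,x)$ be the kernel of $e^{\mp\ii t\Lambda}$ at dyadic frequency $j\ge1$. It is radial and $\|K_j\|_{L^2}\lesssim j^{3/2}$. Stationary phase \cite[\S2.5]{NS} gives
\begin{equation}\label{K1}
|K_j|\lesssim\min(j^3,j^{5/2}|t|^{-3/2}).
\end{equation}
For $j$ larger than a constant and $|x|\le3|t|/4$ the phase is not stationary, so
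\begin{equation}\label{K2}
|K_j|\lesssim j^3(j|t|)^{-10}.
\end{equation}

For \eqref{d1} we may take $k=0$ and $|t|\ge1$. The parts of the input or of the output with $|x|\ge|t|/8$ contribute $O(t^{-2})$, by unitarity. In the remaining part the kernel is evaluated at $|x|\le3|t|/4$, where $\sum_j|K_j|\lesssim|t|^{-3/2}$. Since $\langle x\rangle^{-2}\in L^2$, \eqref{d1} follows.

The $L^2$ norm of $K_j$ on a unit ball centered at $x_0$ is $O(j^{3/2}\langle t\rangle^{-1})$. For $|x_0|\ge|t|/2$ this follows from radial symmetry, and otherwise from \eqref{K1}--\eqref{K2}. Interpolation with \eqref{K1} gives $O(j^{3/2+2\varsigma}\langle t\rangle^{-1-\varsigma})$. The same bounds, multiplied by $j^{-s}$, hold for $\Lambda^{-s}K_j$. We decompose $\Lambda^sf\in L^{2,2}$ over unit cubes and sum in $j$. If $2\varsigma<s-3/2$ we get the first bound in \eqref{d2}.

Finally, $2s>3$, so the kernel of $\Lambda^{-2s}e^{\mp\ii t\Lambda}$ is $O(\langle t\rangle^{-3/2})$. The $TT^*$ argument gives the second bound.
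\end{proof}

\begin{lemma}\label{lem:res}
For each $k\ge0$ the operator $1+R_0(\tau)\tV$ is invertible on $H^{k,-2}$, with inverse bounded uniformly for $\Im\tau\ge0$.
\end{lemma}

\begin{proof}
The operator $R_0(\tau)\tV$ is compact for $\Im\tau>0$, hence also for real $\tau$ by continuity. Let $U=-R_0(\tau)\tV U$. Then $(\cH-\ii P_d-\tau)U=0$, and so $(\cH-\ii-\tau)P_dU=0$. The spectrum of $\cH$ on $\bT$ is real, so $P_dU=0$. Definition \ref{def:stab} now gives $U=0$. The Fredholm alternative proves the claim for bounded $\tau$. For large $\tau$ see Lemma \ref{lem:high}.
\end{proof}

Let $\theta,y$ be $C^1$ on $[0,T]$, with $|\dot\theta-\omega_0|+|\dot y|\le\epsilon_*$. The propagator of $\cH_0(t)=D_m-\dot\theta\Sigma_3+\ii\dot y\cdot\nabla$ is
\[
\cU(t,t')=e^{-\ii(t-t')\cH_0}\mathcal G(t,t'),\qquad\mathcal G(t,t')=\exp\int_{t'}^t\big(\ii(\dot\theta-\omega_0)\Sigma_3+\dot y\cdot\nabla\big).
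\]
The factor $\mathcal G$ is a phase times a translation. Put
\[
\cT U(t)=\int_0^t\cU(t,t')\tV U(t')\,dt',\qquad \cZ=L^\infty_tH^s\cap L^2_tL^\infty_x\cap L^2_t\cY^- .
\]

\begin{proposition}\label{prop:lin}
If $\epsilon_*$ is small, then, with constants independent of $T,\theta,y$,
\begin{gather}
\Big\|\cU(t,0)U_0-\ii\int_0^t\cU(t,t')(F_1+F_2)\,dt'\Big\|_{\cZ}\lesssim\|U_0\|_{H^s}+\|F_1\|_{L^1H^s}+\|F_2\|_{L^2\cY^+},\label{lin1}\\
\|U\|_{L^2\cY^-}\lesssim\|(1+\ii\cT)U\|_{L^2\cY^-}\qquad\text{for all }U\in L^2([0,T],\cY^-).\label{lin2}
\end{gather}
\end{proposition}

\begin{proof}
By Lemma \ref{lem:free}, $\cU(t,t')$ maps $\cY^+$ to $\cY^-\cap L^\infty$ with a norm integrable in $t-t'$. It is unitary on $H^s$. Young's inequality, $TT^*$ and Minkowski's inequality give \eqref{lin1}.

For an interval $J$ with left endpoint $t_0$, let $\cT_J$ be defined like $\cT$, with the integral starting at $t_0$. We first claim that
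\begin{equation}\label{window}
\|U\|_{L^2(J,\cY^-)}\le C_0\|(1+\ii\cT_J)U\|_{L^2(J,\cY^-)}\qquad\text{if }|J|\le M,
\end{equation}
where $C_0$ does not depend on $M$, provided $\epsilon_*M$ is smaller than a fixed constant.

Suppose $\mathcal G\equiv1$. On a half line the Fourier--Laplace transform turns $1+\ii\cT$ into $1+R_0(\tau)\tV$. By Lemma \ref{lem:res} and the Paley--Wiener theorem, $1+\ii\cT$ has a bounded inverse. Uniqueness for Volterra equations then gives \eqref{window} on every interval.

In general we conjugate by $\mathcal G(t,t_0)$, which is bounded on $\cY^\pm$ together with its inverse. This reduces us to the case $\mathcal G\equiv1$, with $\tV$ replaced by $\mathcal G^{-1}\tV\mathcal G$. The latter differs from $\tV$ by $O(\epsilon_*M)$ in $B(\cY^-,\cY^+)$. So \eqref{window} follows by absorption.

Now extend $U$ by zero to $t<0$, and take $J=[t_0,t_0+M]\cap(-\infty,T]$. On $J$ we have
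\[
(1+\ii\cT_J)U=(1+\ii\cT)U-\ii\int_{t'<t_0}\cU(t,t')\tV U(t')\,dt' .
\]
By \eqref{d1} and Cauchy--Schwarz, the squared $\cY^-$ norm of the last term is at most $C\int_{t'<t_0}\langle t-t'\rangle^{-3/2}\|U(t')\|^2_{\cY^-}dt'$. Square \eqref{window} and integrate over $t_0\in\R$. The set of $t_0$ with $t'<t_0\le t\le t_0+M$ has measure $\min(M,t-t')$. With all norms in $L^2\cY^-$, we obtain
\[
M\|U\|^2\lesssim M\|(1+\ii\cT)U\|^2+\|U\|^2\int_0^\infty\min(M,l)\langle l\rangle^{-3/2}dl .
\]
The integral is $O(M^{1/2})$. We fix $M$ large and then $\epsilon_*$ small.
\end{proof}

\section{Coordinates and normal forms}\label{s:nf}

In this section $n\ge1$. If $n=0$ there is no variable $z$, and in later sections one takes $\tY=Y$, $\cR=0$ and $\fm=0$.

Let $\bM$ be the set of minimal elements, for the componentwise order, of $\{\mu\in\mathbb N_0^n:\lambda\cdot\mu>m-\omega_0\}$. They satisfy $2\le|\mu|\le N+1$. For $z\in\C^n$ and $\mu\in\bM$ put
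\[
\fm_\mu=z^\mu,\qquad\fm_{-\mu}=\bar z^\mu,\qquad\fm=\sum_{\mu\in\bM}|z^\mu| .
\]
Then $|z|^{N+1}\lesssim\fm$. We write $f\in\cI$ if $f=\sum_{\nu\in\pm\bM}\fm_\nu f_\nu$ with $f_\nu$ smooth, scalar or $\mathcal S$-valued. Every monomial of degree $2N+1$ is in $\cI$. By Taylor's formula, $f\in\cI$ exactly when its Taylor coefficients in $z,\bar z$ vanish at the finitely many monomials outside $\cI$. These are the $z^\mu\bar z^\nu$ with $\lambda\cdot\mu<m-\omega_0$ and $\lambda\cdot\nu<m-\omega_0$. Let $Z_j=-\ii(z_j\p_{z_j}-\bar z_j\p_{\bar z_j})$.

\subsection{Refined profile}
By Lemma \ref{lem:T}, the eigenpairs continue smoothly to $\lambda_j(\omega)\in\R$ and $\Xi_j(\omega)\in\bX$ for $\omega$ near $\omega_0$, with $[\Xi_j,\Xi_j]=1$. We keep the symbol $\lambda$ for the value at $\omega_0$. The next construction follows \cite{CM}.

\begin{lemma}\label{lem:profile}
There are polynomials $\psi(\omega,z)=\sum z^\mu\bar z^\nu\psi_{\mu\nu}(\omega)$, with $\psi_{\mu\nu}\in\cQ\cap\mathcal S$, and real polynomials $\tilde\lambda_j=\lambda_j(\omega)+\sum_{\nu\ne0}\lambda_{j\nu}(\omega)|z^\nu|^2$, all smooth in $\omega$, such that
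\[
\boldsymbol\psi=\Phi_\omega+\sum_j(z_j\Xi_j+\bar z_j\cJ\Xi_j)+O(|z|^2),\qquad\cR_0:=X(\psi)+\ii\omega\psi-\sum_j\tilde\lambda_jZ_j\psi\in\cI .
\]
\end{lemma}

\begin{proof}
The coefficient of $z^\mu\bar z^\nu$ in $\boldsymbol\psi$ is $U_{\mu\nu}=(\psi_{\mu\nu},\cC\psi_{\nu\mu})\in\bX$. We determine these by induction on $|\mu|+|\nu|\ge2$, for the monomials outside $\cI$. The coefficient of such a monomial in $\ii(\cR_0,\cC\cR_0)$ vanishes if
\[
\big(\cH_\omega-\lambda(\omega)\cdot(\mu-\nu)\big)U_{\mu\nu}=K_{\mu\nu},
\]
where $K_{\mu\nu}\in\bX\cap\mathcal S$ is known from earlier steps. If $z^\mu=z_jz^\nu$, the right side has the extra term $\lambda_{j\nu}\Xi_j$. The equations for $(\mu,\nu)$ and $(\nu,\mu)$ are exchanged by $\cJ$, so we need to solve only one of them.

The number $\lambda\cdot(\mu-\nu)$ lies in the gap. If $\mu=\nu$, the equation has the form $\cL_+\psi_{\mu\mu}=$ known, and $\cL_+$ is invertible. If $z^\mu=z_jz^\nu$, the real choice $\lambda_{j\nu}=-[\Xi_j,K_{\mu\nu}]$ makes it solvable. In the cases not covered by these two and by $\cJ$, the operator is invertible on radial vectors, by (H:4) and Lemma \ref{lem:T}. The solutions are Schwartz functions, since resolvents in the gap preserve $\mathcal S$.
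\end{proof}

For $\nu\in\pm\bM$ let $G_\nu$ be $P_c$ applied to the coefficient of $\fm_\nu$ in $\ii(\cR_0,\cC\cR_0)$ at $\omega_0$. Then $G_{-\mu}=-\cJ G_\mu$. Using Lemma \ref{lem:res}, define $\Upsilon_\nu\in\bigcap_kH^{k,-2}$ by
\begin{equation}\label{Ups}
\Upsilon_\nu=-R_0(\lambda\cdot\nu)\widetilde G_\nu,\qquad\widetilde G_\nu=G_\nu+\tV\Upsilon_\nu\in\mathcal S .
\end{equation}
Hypothesis (H:5) is
\begin{equation}\label{FGR}
\Gamma_\mu:=-\Im[G_\mu,\Upsilon_\mu]>0\qquad\text{for all }\mu\in\bM .
\end{equation}

\begin{lemma}\label{lem:sign}
If $\lambda\cdot\mu<m+\omega_0$ then $\Gamma_\mu\ge0$. This holds for all $\mu\in\bM$ if $3\omega_0>m$.
\end{lemma}

\begin{proof}
As in Lemma \ref{lem:res}, $P_d\Upsilon_\mu=0$. Since $[V\Upsilon_\mu,\Upsilon_\mu]$ is real, $\Gamma_\mu=\Im[\widetilde G_\mu,R_0(\lambda\cdot\mu)\widetilde G_\mu]$. The first component contributes a nonnegative number. The second contributes $0$, because $|\lambda\cdot\mu-\omega_0|<m$. Finally, $\lambda\cdot\mu<2(m-\omega_0)$ by minimality.
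\end{proof}

\subsection{Normal form}
From now on $p=(\theta,y,q,z)$ and $p_0=(0,0,q_0,0)$. Define $\Psi_p$ by \eqref{param}, with $\Psi_{\omega,v,\zeta}$ replaced by
\[
\mathcal B_{v,\zeta}\big(e^{-\ii\omega t}\psi(\omega,e^{-\ii\tilde\lambda t}z)\big)\big|_{t=0}.
\]
Add $\gamma^{-1}\sum\tilde\lambda_jZ_j$ to the field $Y$ of \eqref{Y}. By Lemmas \ref{lem:sym} and \ref{lem:profile}, $X(\Psi_p)-Y^k\p_k\Psi_p\in\cI$.

The vectors $\p_k\boldsymbol\Psi_{p_0}$ are a basis of $\bT$. Hence $\Omega_{kl}=\Omega(\p_k\Psi,\p_l\Psi)$ is invertible for $(q,z)$ near $(q_0,0)$. We call its inverse $\Omega^{kl}$. Define a vector field $\tY$ and a remainder $\cR$ by
\begin{equation}\label{proj}
X(\Psi_p)=\tY^k\p_k\Psi_p+\cR_p,\qquad\Omega(\p_k\Psi_p,\cR_p)=0 .
\end{equation}
Then $\tY-Y$ and $\cR$ are in $\cI$. By \eqref{ham}, $\tY$ is the Hamiltonian field of $E(\Psi_p)$, so it preserves the form $\Omega_{kl}$. All the tensors below have coefficients independent of $\theta$ and $y$.

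\begin{lemma}\label{lem:nf}
There is a change of coordinates $p\mapsto p+\chi(q,z)$, $\chi\in\cI$, after which $\tY-Y$ and $\cR$ are still in $\cI$ and, for each coordinate $p^k$ among $\theta,y,q$,
\begin{equation}\label{nf}
\tY^k-Y^k=O(\fm^2),\qquad\Omega^{kl}\p_l\cR=O(\fm)\ \text{ in }\mathcal S\text{ at }(\theta,y)=0 .
\end{equation}
Moreover, at $(\theta,y)=0$,
\begin{equation}\label{Rexp}
\ii(\cR,\cC\cR)=\sum_{\nu\in\pm\bM}\fm_\nu\big(G_\nu+O(|q-q_0|+|z|)\big),
\end{equation}
where the error terms are smooth and $\mathcal S$-valued.
\end{lemma}

\begin{proof}
Grade tensors by their homogeneity under dilations of $z$, so that $dz_j$ has degree $1$ and $\p_{z_j}$ degree $-1$. Call a tensor invariant if it is fixed by the torus generated by $Z_1,\dots,Z_n$. The expansion of $\tY$ starts with the term of degree $0$,
\[
Y_0=\frac\omega\gamma\p_\theta+v\cdot\p_y+\frac{2\omega}\gamma Z_0+\sum_j\frac{\lambda_j(\omega)}\gamma Z_j,
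\]
where $Z_0$ generates $\eta\mapsto e^{-\ii t}\eta$. This has the form $\sum f_iW_i$, with commuting fields $W_i$ and with $W_if_{i'}=0$ for all $i,i'$.

Consider vector fields, or $2$-forms, homogeneous of degree at most $2N+1$ and with zero torus average. We claim that the Lie derivative $L_{Y_0}$ is invertible on them. Write $L_{Y_0}=S+S'$ with $S=\sum f_iL_{W_i}$. We have $S'\chi=-\sum(\chi f_i)W_i$ on vector fields and $S'=\sum df_i\wedge\iota_{W_i}$ on forms. So $S'$ is nilpotent and commutes with $S$. On the Fourier mode $(i_0,\mu)$ of the action of $Z_0,Z_1,\dots,Z_n$, the operator $S$ is multiplication by $-\ii(2\omega i_0+\lambda(\omega)\cdot\mu)/\gamma$. Only modes with $0<|\mu|\le2N+3$ occur. By (H:4) the modulus of this factor is $\gtrsim1+|i_0|$ for $\omega$ near $\omega_0$. This proves the claim. The inverse preserves vector fields with coefficients in $\cI$, because $\cI$ is generated by monomials.

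We now remove the noninvariant terms of $\tY$ of degrees $1,\dots,2N+1$, one degree at a time. Each step is the time one flow of a field $\chi$ which solves the homological equation. Since $Y$ is invariant and $\tY-Y\in\cI$, we have $\chi\in\cI$. Both $\chi$ and $\tY$, as derivations, map $\cI$ into itself. So the flow of $\chi$ preserves $\cI$, and $[\chi,\tY]\in\cI$. Thus the properties $\tY-Y\in\cI$ and $\cR\in\cI$ survive each step.

An invariant monomial in $\cI$ has the form $|z^\mu|^2$ and is $O(\fm^2)$. Also $|z|^{2N+2}\lesssim\fm^2$. This gives the first bound in \eqref{nf}.

Next expand the identity $L_{\tY}\Omega=0$ by degree. By induction and the claim, the terms of $\Omega$ of degree at most $2N+1$ are invariant. So $\Omega^{kl}$ equals an invariant tensor up to $O(|z|^{2N})=O(\fm)$. For $p^k$ among $\theta,y,q$, the corresponding vector field $\Omega^{kl}\p_l$ is then invariant up to $O(\fm)$. The $z_j$ component of an invariant field is $O(|z_j|)$, and $|z_j||\nabla_{z_j}\cR|\lesssim\fm$. This gives the second bound.

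At $q=q_0$, passing from $\cR_0$ to $\cR$ applies $P_c$ to the coefficient of each $\fm_\nu$. The change of coordinates alters $\fm_\nu$ only by elements of $\cI$ of size $O(|z|\fm)$. This gives \eqref{Rexp}.
\end{proof}

We use these coordinates from now on. The change is the identity to first order at $z=0$.

\section{Non linear dynamics}\label{s:dyn}

\subsection{Modulation}
As long as $u(t)$ stays near the orbit of $\phi$ under phases and translations, the implicit function theorem gives a $C^1$ curve $p(t)$ such that
\begin{equation}\label{orth}
u=\Psi_{p}+\rho,\qquad\Omega(\p_k\Psi_p,\rho)=0\quad\text{for all }k .
\end{equation}
Initially $|p(0)-p_0|+\|\rho(0)\|_{H^s}\lesssim\epsilon$. Put $\rho=e^{-\ii\theta}r(\cdot-y)$ and $R=(r,\cC r)$. On an interval $[0,T]$ define
\[
d=\sup_{[0,T]}\big(|q-q_0|+|z|\big)+\|R\|_{\cZ}+\|\fm\|_{L^2}.
\]
We assume that $d$ is small, and we will prove, uniformly in $T$, that
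\begin{equation}\label{boot}
d\lesssim\epsilon+d^{3/2}.
\end{equation}

Let $\mathcal N=X(\Psi+\rho)-X(\Psi)-X'(\Psi)\rho$. By \eqref{proj},
\begin{equation}\label{rho}
\rho_t=X'(\Psi)\rho+\mathcal N+\cR-(\dot p-\tY)^l\p_l\Psi,
\end{equation}
and $X'(\Psi)\p_k\Psi=\tY^l\p_k\p_l\Psi+\p_k\tY^l\,\p_l\Psi+\p_k\cR$. Differentiate \eqref{orth} in time and use \eqref{ham}. We get
\[
\big(\Omega_{kl}-\Omega(\p_k\p_l\Psi,\rho)\big)(\dot p-\tY)^l=\Omega(\p_k\Psi,\mathcal N)-\Omega(\p_k\cR,\rho).
\]
Therefore
\begin{equation}\label{mod}
(\dot p-\tY)^k=-\Omega^{kl}\,\Omega(\p_l\cR,\rho)+O(\|r\|_{L^\infty}^2).
\end{equation}
Since $\p_l\cR=O(|z|)$, this yields $|\dot p-\tY|\lesssim d\|r\|_{L^\infty}$. In particular $|\dot\theta-\omega_0|+|\dot y|\lesssim d$, and
\begin{equation}\label{osc}
|(\p_t+\ii\lambda\cdot\nu)\fm_\nu|\lesssim d\,(\fm+\|r\|_{L^\infty}),\qquad\nu\in\pm\bM .
\end{equation}
For the coordinates $\theta,y,q$, \eqref{mod} and \eqref{nf} give the better bound
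\begin{equation}\label{slow}
|\dot p^k-Y^k|\lesssim\fm^2+\|r\|^2_{L^\infty}.
\end{equation}
The field $Y$ preserves $\omega,v,\xi_2$ and $|\eta|$. Hence
\begin{equation}\label{q}
\sup|q-q_0|\lesssim\epsilon+d^2 .
\end{equation}

\subsection{Dispersion}
Equation \eqref{rho} becomes
\begin{equation}\label{Req}
\ii R_t=(\cH_0(t)+\tV)R+\sum_{\nu\in\pm\bM}\fm_\nu G_\nu+F_1+F_2 .
\end{equation}
Here $F_1$ is the contribution of $g(r^\dagger\beta r)\beta r$, which vanishes to third order at $r=0$. So $\|F_1\|_{H^s}\lesssim\|r\|_{L^\infty}^2\|r\|_{H^s}$. The term $F_2$ collects the following contributions.
\begin{itemize}
\item The term $\ii P_dR$. By \eqref{orth}, $\|P_dR\|_{\cY^+}\lesssim d\|r\|_{\cY^-}$.
\item The difference between the linearized potentials at $\Psi$ and at $\phi$, applied to $r$. It satisfies the same bound.
\item The rest of $\mathcal N$. It is a sum of products of a component of $\Psi$, two components of $r$ and a smooth function of $(\Psi,r)$. Its $\cY^+$ norm is $O(\|r\|_{H^s}\|r\|_{\cY^-})$.
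\item The last term of \eqref{rho}, which is $O(d\|r\|_{L^\infty})$, and the error in \eqref{Rexp}, which is $O(d\fm)$.
\end{itemize}
Thus $\|F_1\|_{L^1H^s}+\|F_2\|_{L^2\cY^+}\lesssim d^2$. By Duhamel's formula and \eqref{lin1},
\begin{equation}\label{duh}
(1+\ii\cT)R=R^0-\ii\sum_\nu\int_0^t\cU(t,t')\fm_\nu(t')G_\nu\,dt',\qquad\|R^0\|_{\cZ}\lesssim\epsilon+d^2 .
\end{equation}
We apply \eqref{lin2}, and then \eqref{lin1} with $\tV R$ as a source. This gives
\begin{equation}\label{Rbound}
\|R\|_{\cZ}\lesssim\epsilon+d^2+\|\fm\|_{L^2}.
\end{equation}

\begin{lemma}\label{lem:tilde}
The function $\widetilde R=R-\sum_\nu\fm_\nu\Upsilon_\nu$ satisfies $\|\widetilde R\|_{L^2\cY^-}\lesssim\epsilon+d^{3/2}$.
\end{lemma}

\begin{proof}
By \eqref{duh}, \eqref{Ups} and \eqref{R0}, $(1+\ii\cT)\widetilde R=R^0-\ii\sum_\nu\int_0^\infty\mathcal D_\nu(t,l)\,dl$, where
\[
\mathcal D_\nu(t,l)=\Big(\mathbf 1_{l<t}\,\fm_\nu(t-l)\,\cU(t,t-l)-\fm_\nu(t)\,e^{\ii l\lambda\cdot\nu}e^{-\ii l\cH_0}\Big)\widetilde G_\nu .
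\]
By \eqref{d1}, $\|\mathcal D_\nu(\cdot,l)\|_{L^2\cY^-}\lesssim\langle l\rangle^{-3/2}d$. For $l\le1/d$ we use three further bounds. First, $\|(\mathcal G(t,t-l)-1)\widetilde G_\nu\|_{\cY^+}\lesssim ld$, because $\widetilde G_\nu\in\mathcal S$. Second, by \eqref{osc},
\[
\|\fm_\nu(t-l)-e^{\ii l\lambda\cdot\nu}\fm_\nu(t)\|_{L^2(l,T)}\lesssim ld^2 .
\]
Third, $\|\fm_\nu\|_{L^2(0,\min(l,T))}\lesssim l^{1/2}d^2$. Altogether
\[
\|\mathcal D_\nu(\cdot,l)\|_{L^2\cY^-}\lesssim\langle l\rangle^{-3/2}\min(d,\langle l\rangle d^2).
\]
The integral in $l$ is $O(d^{3/2})$, and \eqref{lin2} concludes the proof.
\end{proof}

\section{The Fermi golden rule}\label{s:fgr}

Let $K(p)=(E-\omega_0Q)(\Psi_p)-(E-\omega_0Q)(\phi)$. The point $p_0$ is critical for $K$. The quadratic part of $E-\omega_0Q$ at $\phi$ is $\frac12[\mathbf r,\cH\mathbf r]$, which equals $\sum\lambda_j|z_j|^2$ on the internal modes. So
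\begin{equation}\label{Kcoer}
|z|^2-C|q-q_0|^2\lesssim K\lesssim|z|^2+|q-q_0|^2 .
\end{equation}

Put $Z=\tY-\omega_0\p_\theta=O(d)$. By \eqref{ham} and \eqref{proj}, $\p_kK=-2\Omega_{kl}Z^l$. Also $\tY K=0$, because $\tY$ is the Hamiltonian field of $E$, $\p_\theta$ is that of $Q$, and $E$ does not depend on $\theta$. So \eqref{mod} gives
\[
\dot K=-2\Omega(Z^k\p_k\cR,\rho)+O(d\|r\|^2_{L^\infty}).
\]
We have $Z\fm_\nu=-\ii(\lambda\cdot\nu)\fm_\nu+O(d\fm)$. Use \eqref{Rexp} and the identity $[G_{-\mu},R]=\overline{[G_\mu,R]}$. We obtain
\[
\dot K=2\sum_{\mu\in\bM}\lambda\cdot\mu\ \Im\big(\overline{\fm_\mu}\,[G_\mu,R]\big)+O\big(d\,(\fm^2+\|r\|^2_{L^\infty})\big).
\]

Now substitute $R=\widetilde R+\sum_\nu\fm_\nu\Upsilon_\nu$. The terms with $\nu=\mu$ give $-2\sum\lambda\cdot\mu\,\Gamma_\mu|z^\mu|^2$. If $\nu\ne\mu$, then $\lambda\cdot(\nu-\mu)\ne0$ by (H:4). Integration by parts and \eqref{osc} then give $\int_0^t\overline{\fm_\mu}\fm_\nu\,dt'=O(d^3)$. So \eqref{FGR}, \eqref{Kcoer}, \eqref{q} and Lemma \ref{lem:tilde} imply
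\[
\sup|z|^2+\|\fm\|^2_{L^2}\lesssim\epsilon^2+d^3+\|\fm\|_{L^2}(\epsilon+d^{3/2}).
\]
Together with \eqref{q} and \eqref{Rbound}, this proves \eqref{boot}.

\begin{proof}[End of the proof of Theorem \ref{th:main}]
The quantity $d$ is continuous in $T$, and it is $O(\epsilon)$ at $T=0$. By \eqref{boot} and the local theory, the solution is global and $d\lesssim\epsilon$ on $[0,\infty)$. This is orbital stability. Since $\fm\in L^2$ and $\dot z$ is bounded, $z(t)\to0$.

Apply \eqref{lin1} to \eqref{Req} on intervals $[t_1,t_2]$, with $\tV R$ as a source. We see that $\cU(0,t)R(t)$ is Cauchy in $H^s$. Up to a fixed phase and translation, its first component is $e^{\ii tD_m}\rho(t)$. So $\rho(t)-e^{-\ii tD_m}h_+\to0$ in $H^s$, for some $h_+$ with $\|h_+\|_{H^s}\lesssim\epsilon$. By \eqref{d2} and density, $\|\rho(t)\|_{L^\infty}\to0$.

The right side of \eqref{slow} therefore tends to $0$, and its integral is $O(\epsilon^2)$. Put $\vartheta=\int_0^t\omega/\gamma$. Then $\omega$, $v$, $\xi_2$, $\theta-\vartheta$ and $e^{2\ii\vartheta}\eta$ converge, and $\dot y-v\to0$. Finally,
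\[
e^{-\ii\theta}\Psi_{\omega,v,(\xi,\eta)}=\Psi_{\omega,v,\zeta}\qquad\text{with }\zeta=(e^{-\ii\theta}\xi,e^{\ii\theta}\eta),
\]
and $e^{\ii\vartheta}\zeta$ converges to some $\zeta_+=(\se_1,0)+O(\epsilon)$. This gives \eqref{asym}.
\end{proof}

\section{Examples}\label{s:ex}

\subsection{The nonrelativistic limit}
Let $h_0\in C^\infty(\R,\R)$ with $h_0(0)=0$, and let $\varpi_0>0$. Let $\varphi>0$ be a radial, exponentially decaying solution of $-\Delta\varphi+\varpi_0\varphi=h_0(\varphi^2)\varphi$. Put
\[
U=h_0(\varphi^2),\qquad W=h_0'(\varphi^2)\varphi^2,\qquad A=-\Delta+\varpi_0-U .
\]
For $\Im k\ge0$ let $R_\Delta(k)$ be convolution with $e^{\ii k|x|}/(4\pi|x|)$. As an operator $L^{2,2}\to L^{2,-2}$ it is compact and continuous in $k$, and by \cite{Agmon}
\begin{equation}\label{agmon}
\|R_\Delta(k)\|\lesssim\langle k\rangle^{-1},\qquad\|\nabla R_\Delta(k)\|\lesssim1 .
\end{equation}
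For $\Im\tau\ge0$ let $k_1=\ii\sqrt{\varpi_0-\tau}$ and $k_2=\ii\sqrt{\varpi_0+\tau}$, continued from $\Im\tau>0$. Consider the following conditions, in which all unknowns belong to $L^{2,-2}$.
\begin{itemize}
\item[(N:1)] If $\Im k\ge0$ and $0\ne w=R_\Delta(k)Uw$, then $k^2=-\varpi_0$ and $w\in\C\varphi$.
\item[(N:2)] $A-2W$ is invertible on radial functions, and $\langle\varphi,(A-2W)^{-1}\varphi\rangle\ne0$.
\item[(N:3)] Let $\Im\tau\ge0$ and $w_j=R_\Delta(k_j)(Uw_j+Wf)$ for $j=1,2$, where $f=w_1+w_2$. If $f$ is orthogonal to $\varphi,x_1\varphi,x_2\varphi,x_3\varphi$, then $f=0$.
\end{itemize}

\begin{proposition}\label{prop:transfer}
Assume {\rm(N:1)--(N:3)}, and let the interior of the compact interval $I$ contain $[0,\max\varphi^2]$. Then $h_0,I,\varpi_0$ have the property in Theorem \ref{th:ex} for some $\delta_0>0$.
\end{proposition}

\begin{proof}
In the variables $2mc^{-2}t$ and $2mc^{-1}x$, equation \eqref{NLDE} with $g=2mc^{-2}h$ becomes
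\[
\ii u_t=D^cu-h(u^\dagger\beta u)\beta u,\qquad D^c=-\ii c\,\alpha\cdot\nabla+\tfrac12c^2\beta,
\]
and the frequency becomes $\omega=c^2/2-\varpi$. We work in these variables. For $\Im\mathsf E\ge0$,
\begin{equation}\label{Rc}
(D^c-\mathsf E)^{-1}=\Big(\frac\beta2+\frac{\mathsf E}{c^2}-\frac\ii c\,\alpha\cdot\nabla\Big)R_\Delta(k),\qquad k^2=\frac{\mathsf E^2}{c^2}-\frac{c^2}4 .
\end{equation}
Let $P_\pm=(1\pm\beta)/2$. We regard $\se_1,\se_2$ as vectors of the range of $P_+$.

\emph{Existence.} The stationary equation is
\[
\phi=\big(P_+-c^{-2}\varpi-\ii c^{-1}\alpha\cdot\nabla\big)(-\Delta+\varpi-c^{-2}\varpi^2)^{-1}h(\phi^\dagger\beta\phi)\beta\phi .
\]
For small $\delta>0$ the right side is a $C^1$ map of $(c^{-1},\varpi,h,\phi)\in\R^2\times C^4(I)\times(\cQ\cap e^{-\delta\langle x\rangle}H^2)$ near the point $(0,\varpi_0,h_0,\varphi\se_1)$, which is a solution. The linearized equation at that point is the identity on the lower component and $(-\Delta+\varpi_0)^{-1}(A-2W)$ on the upper one. It is invertible by (N:2).

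The implicit function theorem gives solutions $\phi$. For smooth $h$ they satisfy (H:2), by iteration of the equation. As $(c^{-1},\varpi,h)\to(0,\varpi_0,h_0)$,
\[
\phi\to\varphi\se_1,\qquad\p_\omega\phi\to(A-2W)^{-1}\varphi\,\se_1\qquad\text{in }e^{-\delta\langle x\rangle}H^2 .
\]

\emph{Linear stability.} Suppose that Definition \ref{def:stab}, with $n=0$, fails along such a sequence of parameters. We omit the index of the sequence and pass to subsequences freely. There are $\tau$ and $(u_1,u_2)$, of norm $1$ in $L^{2,-2}$ and $[\cdot,\cdot]$-orthogonal to $\bT$, such that
\begin{align*}
u_1&=(D^c-\tau-\omega)^{-1}(h\beta u_1+h'\sigma\beta\phi),\\
u_2&=(D^c-\tau+\omega)^{-1}(h\beta u_2+h'\sigma\beta\,\cC\phi),\qquad\sigma=\phi^\dagger\beta u_1-(\cC\phi)^\dagger\beta u_2 .
\end{align*}
In \eqref{Rc} we have $|\mathsf E|/c^2\le\frac12+|k|/c$. By \eqref{agmon}, the operator \eqref{Rc} therefore converges in the norm of $B(L^{2,2},L^{2,-2})$. The limit is $0$ if $|k|\to\infty$. Otherwise $\pm\mathsf E-c^2/2\to k^2$ for one of the signs, and the limit is $\pm P_\pm R_\Delta(k)$.

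These limits are compact, so $(u_1,u_2)$ converges strongly to a nonzero pair, which we denote in the same way. In particular one of the sequences $\tau-2\omega$, $\tau+2\omega$, $\tau$ is bounded.

Let $\tau-2\omega$ be bounded. In the limit $u_1=0$ and $u_2=P_+u_2$. Hence $\sigma=0$ and $u_2=R_\Delta(k)Uu_2$. By (N:1), $u_2$ is $\varphi$ times a constant vector. But $\bT$ contains $(0,\phi_\eta)$ for all $\eta$, so $u_2=0$, a contradiction. The case of bounded $\tau+2\omega$ is the same, with $u_1=P_-u_1$ and $(\cC\phi_\eta,0)\in\bT$.

Let $\tau$ converge. In the limit $u_1=w_1\se_1+w_1'\se_2$ and $u_2=w_2\,\cC\se_1+w_2'\,\cC\se_2$, and $\sigma=\varphi(w_1+w_2)$. So $w_1,w_2$ solve the system in (N:3), and $w_j'=R_\Delta(k_j)Uw_j'$. We pass to the limit in the orthogonality to the vectors \eqref{tangent}.
\begin{itemize}
\item The vectors $\phi_{\se_2},\ii\phi_{\se_2}$ give $w_j'\perp\varphi$. So $w_j'=0$ by (N:1).
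\item In the present variables the boost vectors are multiples of $(\ii x_j+\frac c{2\omega}\alpha_j)\phi$, which tend to $\ii x_j\varphi\se_1$. Together with $\ii\phi$ they give $w_1+w_2\perp\varphi,x_j\varphi$. So $w_2=-w_1$ by (N:3), and then $w_1\in\C\varphi$ by (N:1).
\item The vector $\p_\omega\phi$ gives $w_1-w_2\perp(A-2W)^{-1}\varphi$. So $w_1=0$ by (N:2).
\end{itemize}
Thus the limit vanishes, which is again a contradiction.
\end{proof}

\subsection{A square well}
Let $\kappa=2\pi/(3\sqrt3)=1.2091\ldots$ and $r=|x|$. Fix a smooth nonincreasing function $\chi$, equal to $1$ on $(-\infty,-1]$ and to $0$ on $[1,\infty)$. For $0<\delta<1/4$ put
\[
U_\delta=4\kappa^2\chi\big((r-1)/\delta\big),\qquad U_0=4\kappa^2\mathbf 1_{r<1}.
\]
For the well $4\kappa^2\mathbf 1_{r<L}$, the two largest eigenvalues of the zero energy Birman--Schwinger operator are $(4\kappa L/\pi)^2$, which is simple, and $(2\kappa L/\pi)^2$. For $3/4\le L\le5/4$ the first is $>1$ and the second is $<1$. By monotonicity, $-\Delta-U_\delta$ has exactly one negative eigenvalue $-\varpi_\delta$, and $0$ is neither an eigenvalue nor a resonance. There are no nontrivial outgoing or incoming solutions at positive energy \cite{Agmon}. This is (N:1), with $\varpi_\delta$ in the role of $\varpi_0$.

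Let $\varphi_\delta>0$ be the normalized ground state. Since $\sqrt3\kappa\cot(\sqrt3\kappa)=-\kappa$, at $\delta=0$ the eigenvalue is $-\kappa^2$, and $\varphi'/\varphi=-(1+\kappa)$ at $r=1$. As $\delta\to0$ the eigenvalue converges, and $\varphi_\delta$ converges in $C^1_{\rm loc}$ and in exponentially weighted $L^2$.

The function $(r^2\varphi_\delta')'=r^2(\varpi_\delta-U_\delta)\varphi_\delta$ changes sign once, so $\varphi_\delta'<0$ for $r>0$. For $\delta>0$ we may therefore \emph{define} $h_0$ by $h_0(\varphi_\delta^2)=U_\delta$, and extend it by constants. It is smooth and nondecreasing, zero near $(-\infty,0]$ and constant near $+\infty$. The function $W=U_\delta'\varphi_\delta/(2\varphi_\delta')\ge0$ is supported in $|r-1|\le\delta$, and
\begin{equation}\label{nu}
\int_0^\infty W\,dr\ \longrightarrow\ \nu:=\frac{2\kappa^2}{1+\kappa},\qquad\frac1\nu=0.755\ldots
\end{equation}

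It remains to prove (N:2) and (N:3) for small $\delta$. Consider
\[
F(\tau)=(A-\tau)^{-1}+(A+\tau)^{-1}=2A(A^2-\tau^2)^{-1},
\]
with boundary values taken from $\Im\tau>0$. The pole at $\tau=0$ cancels, and $F(0)$ is $2A^{-1}$ composed with the projection onto $\varphi^\perp$. Write functions of angular momentum $\ell$ as $r^{-1}w(r)$ times a spherical harmonic. Let $G^\delta_\ell(r,r';\tau)$ and $F^\delta_\ell(r,r';\tau)$ be the kernels of $(A-\tau)^{-1}$ and $F(\tau)$ acting on $w\in L^2(dr)$. Put $G_\ell(\tau)=G^0_\ell(1,1;\tau)$ and $F_\ell(\tau)=F^0_\ell(1,1;\tau)$.

\begin{lemma}\label{lem:F}
For $\Im\tau\ge0$, we have $\nu F_\ell(\tau)=1$ only if $(\ell,\tau)=(1,0)$. Moreover $\nu F_0(0)<1$.
\end{lemma}

\begin{proof}
By the spectral theorem,
\[
F_\ell(\tau)=\int_{[\kappa^2,\infty)}\frac{2t}{t^2-\tau^2}\,d\mu_\ell(t)
\]
for a nonzero positive measure $\mu_\ell$. So $F_\ell$ is not real when $\tau^2\notin\R$, and it is strictly increasing in $\tau^2\in(-\infty,\kappa^4]$.

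Let $w_{\rm in}$ be the regular solution in $r<1$, and $w_{\rm out}$ the decaying or outgoing solution in $r>1$. Then
\begin{equation}\label{Gl}
G_\ell=\frac{w_{\rm in}}{w_{\rm in}'-w_{\rm in}w'_{\rm out}/w_{\rm out}}\bigg|_{r=1}.
\end{equation}
For $\ell=1$ and $\tau=0$ both solutions are $r\varphi'$. The jump of $\varphi''$ gives $1/G_1(0)=4\kappa^2/(1+\kappa)=2\nu$. So $\nu F_1(0)=1$. Formula \eqref{Gl} also gives
\begin{gather*}
G_0(\kappa^2)=\frac{\tan2\kappa}{2\kappa}<0,\qquad G_0(-\kappa^2)=\frac1{\sqrt2\kappa\,(1+\cot\sqrt2\kappa)}=0.680\ldots,\\
G_2(\kappa^2)=\frac{j_2(2\kappa)}{2\kappa j_1(2\kappa)}=\frac3{4\kappa^2}-\frac1{1-2\kappa\cot2\kappa}=0.245\ldots,
\end{gather*}
where $j_\ell$ are the spherical Bessel functions. Below the spectrum, $G_\ell(\tau)$ increases with $\tau$ and decreases with $\ell$. Hence $F_0(\kappa^2)<0.69$, and $F_\ell(\kappa^2)\le2G_2(\kappa^2)<0.5$ for $\ell\ge2$. By \eqref{nu} and monotonicity, the lemma holds for $\tau^2\le\kappa^4$.

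Let $\tau>\kappa^2$; the case $\tau<-\kappa^2$ is its complex conjugate. Then $G_\ell(-\tau)$ is real, and $\Im(w'_{\rm out}/w_{\rm out})>0$ in \eqref{Gl}. So $G_\ell(\tau)$ is either nonreal or zero. In the second case $F_\ell(\tau)=G_\ell(-\tau)\le G_0(-\kappa^2)<1/\nu$.
\end{proof}

\begin{lemma}\label{lem:unif}
On $0<r,r'\le2$, the kernel $F^\delta_\ell(r,r';\tau)$ tends to $0$ as $\ell+|\tau|\to\infty$, uniformly in $r,r',\delta$. For fixed $\ell$ it is jointly continuous in $(\delta,r,r',\tau)$, for $0\le\delta<1/4$ and $\Im\tau\ge0$.
\end{lemma}

\begin{proof}
With $P_\ell$ the Legendre polynomial, the kernel of $R_\Delta(k)$ in the sector $\ell$ is
\[
\frac12\int_{|r-r'|}^{r+r'}e^{\ii k\varrho}P_\ell\Big(\frac{r^2+r'^2-\varrho^2}{2rr'}\Big)\,d\varrho .
\]
It tends to $0$ uniformly as $\ell\to\infty$, because $|P_\ell|\le1$ and $P_\ell\to0$ locally uniformly in $(-1,1)$. For fixed $\ell$ it is $O(1/|k|)$, by an integration by parts.

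The kernel $G^\delta_\ell$ solves the resolvent equation on $C([0,2])$, with this free kernel and the potential $U_\delta$. The Neumann series gives the first claim. The potential $U_\delta$ is continuous in $\delta$ with values in $L^1(dr)$. By (N:1) the resolvent equation is uniquely solvable if $(\ell,\tau)\ne(0,0)$, and this gives continuity there. Near $\tau=0$ the kernel $F^\delta_0$ is holomorphic in $\tau$, and continuity follows from Cauchy's formula.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:ex}]
By Proposition \ref{prop:transfer} it suffices to check (N:2) and (N:3) for some small $\delta>0$.

By \eqref{nu} and Lemma \ref{lem:unif}, the norm of $W^{1/2}F(0)W^{1/2}$ on radial functions tends to $\nu F_0(0)<1$. So $A-2W$ is positive definite on radial functions orthogonal to $\varphi$. On the other hand $\langle\varphi,(A-2W)\varphi\rangle<0$. A radial element of the kernel would span with $\varphi$ a plane on which $A-2W\le0$, and this plane would meet $\varphi^\perp$. So $A-2W$ is invertible on radial functions. If $f=(A-2W)^{-1}\varphi$ were orthogonal to $\varphi$, then $\langle f,(A-2W)f\rangle=0$, which is impossible. This is (N:2).

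Let $f$ be as in (N:3). Then $f=F(\tau)Wf$. For $\tau\ne0$ this follows from (N:1). For $\tau=0$ it follows from $Af=2Wf$ and $f\perp\varphi$. Each spherical component of $f$ satisfies the same equation and the same orthogonality conditions.

Suppose that (N:3) fails along a sequence $\delta\to0$. Take a nonzero component $w$, and normalize it by $\sup_{|r-1|\le\delta}|w|=1$. By Lemma \ref{lem:unif}, $\ell$ and $\tau$ stay bounded. Along a subsequence, $\ell$ is constant, $\tau\to\tau_*$ and $\int Ww\,dr\to b$. On $|r-1|\le\delta$ we then have $w=bF_\ell(\tau_*)+o(1)$. Hence $b\ne0$ and $b=\nu F_\ell(\tau_*)b$.

By Lemma \ref{lem:F}, $\ell=1$ and $\tau_*=0$. In this sector $0$ is in the resolvent set of $A$, so $w\to2b\,G_1^0(\cdot,1;0)$ in $L^2(dr)$. The function $G^0_1(\cdot,1;0)$ is positive. This contradicts $\int wr^2\varphi_\delta\,dr=0$, which expresses the orthogonality to the $x_j\varphi_\delta$.
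\end{proof}

\subsection{Proof of Proposition \ref{prop:counter}}
Let $\cL_-\chi=\lambda\chi$ with $\chi\in\cQ$ and $\|\chi\|_{L^2}=1$. The eigenvalue is simple on $\cQ$, since the radial system has only one regular solution up to a factor. We have $\phi^\dagger\beta\chi_{\se_2}=0$. So $(\chi_{\se_2},0)$ is a nonradial eigenvector of $\cH$, of positive signature.

For small $\epsilon$ consider the following system for $\psi,\chi'\in\cQ$ and $\lambda'\in\R$, with $\|\chi'\|_{L^2}=1$:
\[
(D_m-g(\varrho)\beta-\omega_0)\psi=0,\qquad(D_m-g(\varrho)\beta-\omega_0-\lambda')\chi'=0,\qquad\varrho=\psi^\dagger\beta\psi+\epsilon^2\chi'^\dagger\beta\chi' .
\]
At $\epsilon=0$ its linearization at $(\phi,\chi,\lambda)$ is triangular and invertible. So it has solutions near that point, in any fixed $H^k$. Then
\[
u=e^{-\ii\omega_0t}\psi+\epsilon\,e^{-\ii(\omega_0+\lambda')t}\chi'_{\se_2}
\]
satisfies $u^\dagger\beta u=\varrho$, and it solves \eqref{NLDE}.

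Suppose that \eqref{asym} holds for this $u$. The first two terms in \eqref{asym} stay in compact sets up to translations, while the free wave tends to $0$ in $L^\infty$. So $h_+=0$. By recurrence, $u(0)$ is then the initial value of a wave \eqref{waves}, and $u$ is that wave. Its orbit is precompact, so $v_+=0$ and its frequencies are among $\pm\omega_+$. But $u$ has two distinct positive frequencies. \qed

\appendix
\section{Resolvent estimates}

The idea of estimating a high power of the operator comes from \cite{EGS}, and it is also used in the Appendix of \cite{BC}.

\begin{lemma}\label{lem:high}
For large $|\tau|$ with $\Im\tau\ge0$, the operator $1+R_0(\tau)\tV$ has a uniformly bounded inverse on $H^{k,-2}$.
\end{lemma}

\begin{proof}
By \eqref{R0} and the Riemann--Lebesgue lemma, $R_0(\tau)$ and its adjoint tend strongly to $0$ as $|\tau|\to\infty$. So $R_0(\tau)P_d\to0$ in norm, and it suffices to treat $1+R_0(\tau)V$.

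Write $V=wV_0w$, where $w=e^{-\delta\langle x\rangle}$ and $V_0$ is bounded with all its derivatives. Put $M(\tau)=wR_0(\tau)wV_0$, acting on $H^k$. We have $(R_0V)^{\ell+2}=R_0wV_0M^{\ell+1}w$. It is therefore enough to show that
\begin{equation}\label{power}
\lim_{\ell\to\infty}\ \limsup_{|\tau|\to\infty}\|M(\tau)^{\ell+1}\|=0 .
\end{equation}
If $\Im\tau\to\infty$ then $M(\tau)\to0$. So we may assume $\pm\Re\tau\to\infty$, and then $\|R_0(\tau)\Pi_\mp\|_{H^k\to H^k}\to0$. Hence
\[
M(\tau)^{\ell+1}=\ii^\ell\int_{\R_+^\ell}e^{\ii\tau T_\ell}B(t)M(\tau)\,dt+o(1),\qquad B(t)=\prod_{j=\ell}^1we^{-\ii t_j\cH_0}\Pi_\pm wV_0,
\]
where $T_j=t_1+\dots+t_j$ and $T_0=0$. By \eqref{d1}, $\|B(t)\|\le C^\ell\prod\langle t_j\rangle^{-3/2}$. If $\mathcal K$ is compact, then $\mathcal KM(\tau)\to0$ in norm. By Fatou's lemma, the upper limit in \eqref{power} is thus at most $C\int\|B(t)\|_{\rm ess}\,dt$, where $\|\cdot\|_{\rm ess}$ is the norm modulo compact operators.

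Fix $t$. We have $e^{-\ii t_j\cH_0}\Pi_\pm=e^{\mp\ii t_j\Lambda}e^{\ii t_j\omega_0\Sigma_3}\Pi_\pm$. By Egorov's theorem, $e^{\pm\ii T_\ell\Lambda}B(t)$ is a pseudodifferential operator of order $0$ with rapid decay in $x$. Its principal symbol is bounded by $C^\ell\prod_{j=0}^\ell w(x\pm T_j\xi/|\xi|)$. The essential norm of such an operator is at most the supremum of the norm of its principal symbol \cite[\S18.1]{Hormander}.

For a unit vector $e$, pairing the indices $j$ and $\ell-j$ gives
\[
\sum_{j=0}^\ell|x+T_je|\ \ge\sum_{j<\ell/2}(T_{\ell-j}-T_j)=\sum_{i=1}^\ell\min(i,\ell+1-i)\,t_i .
\]
Therefore
\[
\int\|B(t)\|_{\rm ess}\,dt\le\frac{(C/\delta)^\ell}{\prod_{i=1}^\ell\min(i,\ell+1-i)},
\]
which tends to $0$ as $\ell\to\infty$.
\end{proof}

\end{document}
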